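# Multiple correlations of commuting transformations along polynomials, primes and Hardy sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le proved that the null part of a multiple correlation sequence of one transformation stays null along polynomials and polynomials of primes, and, for linear iterates, along Hardy sequences. We prove this for any number of commuting transformations, with no ergodicity or independence assumption. We also show that multiple ergodic averages of commuting transformations along $\lfloor n^c\rfloor$, for non-integer $c>0$, converge in $L^2$ to the same limit as along $n$. This proves Conjectures 1 and 3 stated by Frantzikinakis and Kuca, who had settled them for two transformations.

## 1. Introduction

Let $T_1,\dots,T_\ell$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$. For $f_0,\dots,f_\ell\in L^\infty(\mu)$ and integer-valued polynomials $p_1,\dots,p_\ell$, put
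$$C(m)=\int f_0\cdot T_1^{p_1(m)}f_1\cdots T_\ell^{p_\ell(m)}f_\ell\,d\mu. \tag{1}$$
We call $C$ *linear* if every $p_j$ has degree at most one.

A *basic nilsequence* is a sequence $F(g^mx)$, where $F$ is continuous on a nilmanifold. A *nilsequence* is a uniform limit of basic ones. A bounded sequence $e$ is *null along* $(r_n)$ if $\frac1N\sum_{n\le N}|e(r_n)|\to0$, and *null* if this holds for $r_n=n$.

Write $\wp_n$ for the $n$th prime, and $\mathcal P$ for the set of nonconstant integer-valued polynomials with positive leading coefficient. An eventually positive Hardy field function $a$ of polynomial growth is *admissible* if
$$|a(t)-cp(t)|/\log t\to\infty\qquad\text{for all }c\in\mathbb R,\ p\in\mathbb Z[t].$$
Examples are $t\log t$, $\sqrt2t^2+t$, and $t^c$ for non-integer $c>0$.

### Previous results

For one transformation, $C$ is a nilsequence plus a null sequence, by Bergelson, Host and Kra [BHK] and Leibman [Lei]. Le [Le] proved that the null part is null along $Q(n)$ and $Q(\wp_n)$ for polynomials $Q$. For linear $C$ he proved the same along $\lfloor a(n)\rfloor$ for admissible $a$.

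For commuting transformations, the best results I know are the following.

* After the approximate decompositions of [F15, LMR], Leng [Len] proved the exact decomposition for linear $C$, also along $\wp_n$.
* Frantzikinakis and Kuca [FK1] proved the decomposition for pairwise independent $p_j$. Andreevski and Hernández [AH] proved it for all polynomial iterates, even for nilpotent actions. Their theorem does not control the null part along sparse sequences.
* Frantzikinakis and Kuca [FK2] proved Le's conclusions for linear $C$ with $\ell=2$. For $\ell=2$ they also proved Theorem B below with weak convergence, and Corollary C. They credit Daskalakis with the weak limit formula for $a(t)=t^c$, $1<c<23/22$.

### New results

**Theorem A.** For every sequence (1) there is a nilsequence $\psi$ such that $e=C-\psi$ has the following properties.

(a) It is null along $Q(n)$ and along $Q(\wp_n)$ for every $Q\in\mathcal P$.

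(b) If $C$ is linear, it is also null along $\lfloor a(n)\rfloor$ for every admissible $a$, and along $\lfloor\wp_n^c\rfloor$ for every $c>0$.

**Theorem B.** Let $r_n=\lfloor a(n)\rfloor$ with $a$ admissible, or $r_n=\lfloor\wp_n^c\rfloor$ with $c>0$ not an integer. Then for every $\ell$, in $L^2(\mu)$,
$$\lim_{N\to\infty}\frac1N\sum_{n\le N}T_1^{r_n}f_1\cdots T_\ell^{r_n}f_\ell=\lim_{N\to\infty}\frac1N\sum_{n\le N}T_1^nf_1\cdots T_\ell^nf_\ell .$$

**Corollary C.** Let $r_n$ be as in Theorem B, or let $r_n=Q(n)$, where $Q\in\mathbb Z[t]$ is nonconstant and has a root modulo every positive integer. If $\mu(A)>0$, then
$$\lim_{N\to\infty}\frac1N\sum_{n\le N}\mu(A\cap T_1^{-r_n}A\cap\dots\cap T_\ell^{-r_n}A)>0.$$

Le's theorem is the case $T_1=\dots=T_\ell$ of Theorem A. The linear case of Theorem A proves [FK2, Conjecture 3], with one $\psi$ for all the subsequences. Theorem B proves Frantzikinakis's conjecture [FK2, Conjecture 1], with norm convergence, which [FK2] leaves open even for $\ell=2$.

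We do not treat mixed iterates $\prod_iT_i^{p_{ij}(m)}$, nilpotent actions, or nonlinear $C$ along Hardy sequences.

### Method

We enlarge (1) by a block of factors driven by one extra transformation that fixes $f_1,\dots,f_\ell$, and move the $f_j$ into this block one at a time. Section 3 gives a seminorm estimate for a product of several factors at once. It yields control by a box seminorm whose only repeated directions are $T_1,\dots,T_\ell$. The repetitions of $T_i$ can then be removed at the function $f_i$. No inverse theorem with several repeated directions is needed.

The proof borrows PET induction [B], Host's cube extensions [H], dual–difference interchange [PP], and the idea of smoothing seminorms by passing control between functions [FK1]. The deductions in Section 7 follow [FK2].

## 2. Tools

A *system* is a probability space with a measure preserving action $(T^v)_{v\in\mathbb Z^d}$. When applying a result to countably many functions, we may pass to a separable factor and assume the space standard. All functions are bounded. A *polynomial* $\mathbb Z^L\to\mathbb Z^d$ has integer-valued polynomial coordinates. A subgroup $G\le\mathbb Z^d$ is *saturated* if $\mathbb Z^d/G$ is torsion-free. We write $\mathcal I_G$ for the $\sigma$-algebra of $G$-invariant sets.

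**Means.** A *polynomial product* is a sequence $\Phi_n=\prod_iT^{p_i(n)}f_i$, $n\in\mathbb Z^L$. By [W, ZK], its averages along every Følner sequence converge in $L^2$ to one limit $\mathbb E_n\Phi_n$. Hence means of polynomial products over several groups of variables may be taken jointly, or successively in any order. We call this *Fubini*.

**Box seminorms** [H, TZ]. Let $E=(G_1,\dots,G_k)$ be a list of subgroups, and write $h\in E$ for $h\in\prod G_i$. A transformation in a list stands for the group it generates. With $\mathcal C$ denoting conjugation, set
$$\Delta_hf=\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}T^{\omega\cdot h}f,\qquad \|f\|_E^{2^k}=\mathbb E_{h\in E}\int\Delta_hf,\qquad \mathcal D_Ef=\mathbb E_{h\in E}\prod_{\omega\ne0}\mathcal C^{|\omega|}T^{\omega\cdot h}f .$$

The cube system $X^{[E]}=X^{\{0,1\}^k}$ has the diagonal action and the measure given by $\int\bigotimes f_\omega=\mathbb E_h\int\prod T^{\omega\cdot h}f_\omega$. For $v\in G_i$, this measure is also preserved by applying $T^v$ to the coordinates with $\omega_i=1$. Put $f^{[E]}=\bigotimes\mathcal C^{|\omega|}f$.

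The seminorm does not depend on the order of the list, and
$$\|f\|_G=\|\mathbb E(f|\mathcal I_G)\|_2,\qquad \|f\|_{E,F}^{2^{|E|+|F|}}=\mathbb E_{h\in E}\|\Delta_hf\|_F^{2^{|F|}}=\|f^{[E]}\|_F^{2^{|F|}}. \tag{2}$$
By (2), lengthening the list or shrinking its groups cannot decrease the seminorm. Also by (2), for nonempty $E$, $G$-invariant $v$ and $c\in\mathbb N$,
$$\|f\otimes\bar f\|_E\le\|f\|_{E,G}^2,\qquad \|fv\|_{E,G}\le\|v\|_\infty\|f\|_{E,G},\qquad \|f\|_{E,R^c}^{2^{|E|+1}}\le c\,\|f\|_{E,R}^{2^{|E|+1}}. \tag{3}$$

There is a factor $\mathcal Z_E$ such that $\|f\|_E=0$ if and only if $\mathbb E(f|\mathcal Z_E)=0$. The functions $\mathcal D_Ef$ are $\mathcal Z_E$-measurable. Their span is dense in $L^1(\mathcal Z_E)$, by Hahn–Banach and the identity $\int f\,\mathcal D_Ef=\|f\|_E^{2^k}$.

**Quoted results.**

**(R1)** [H, Proposition 1]. For commuting $R_j$ and $|f_j|\le1$,
$$\Big\|\mathbb E_m\prod_{j\le k}R_j^mf_j\Big\|_2\le\|f_1\|_{R_1,R_1R_2^{-1},\dots,R_1R_k^{-1}}.$$
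For $k\ge2$, composing with $R_k^{-m}$ gives $|\mathbb E_m\int\prod_jR_j^mf_j|\le\|f_1\|_{R_1R_2^{-1},\dots,R_1R_k^{-1}}$.

**(R2)** [DFKS, Theorem 2.5 of the arXiv version]. Given finitely many nonconstant polynomials $q_b:\mathbb Z^L\to\mathbb Z^d$, there is a list $E$ of nonzero saturated subgroups such that, in every system, $\mathbb E_n\int f\prod_bT^{q_b(n)}g_b\ne0$ implies $\|f\|_E>0$. (To obtain this form, merge factors whose polynomials differ by constants, and compose with $T^{-q_1(n)}$.)

**(R3)** [Le, Theorem 1.1]. For one transformation $U$ and integer-valued polynomials $q_r$, the sequence $\int\prod_rU^{q_r(m)}g_r$ is a nilsequence plus a sequence null along every $Q\in\mathcal P$. (Splitting into residue classes reduces to $Q\in\mathbb Z[t]$.)

**(R4)** [F10, Theorem 2.2]. Theorem B holds for $r_n=\lfloor a(n)\rfloor$ when $T_j=U^j$.

**Array spaces.** Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. The bounded arrays $(\phi_{N,n})$ of elements of $L^\infty(X)$ form a commutative $C^*$-algebra with the state
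$$\lim_{N\to\mathcal U}\frac1N\sum_{n\le N}\int\phi_{N,n}\,d\mu .$$
By Gelfand's theorem, they are functions on a probability space $Y$ whose integral is this state. Sequences $(\phi_n)$ are arrays independent of $N$.

Every sequence $v(n)\in\mathbb Z^d$ defines a measure preserving transformation of $Y$, by $(\phi_{N,n})\mapsto(T^{v(n)}\phi_{N,n})$. Constant arrays and constant $v$ make $Y$ an extension of $X$. The same construction works for $n\in[1,N]^L$.

**Lemma 2.1.** Let $D$ be the conditional expectation of $g$ on an invariant $\sigma$-algebra. If $\|D\|_{E,B}>0$, then $\|g\|_{E,B}>0$ and
$$\mathbb E_{h\in E}\int\Delta_hg\cdot\mathcal D_B(\Delta_hD)>0.$$

*Proof.* Assume $|g|\le1$. For a family of functions bounded by $1$, write
$$\langle f_\omega\rangle=\mathbb E_{h\in(E,B)}\int\prod_\omega\mathcal C^{|\omega|}T^{\omega\cdot h}f_\omega.$$
Average first in $h_i$, and use the mean ergodic theorem and Cauchy–Schwarz. This gives $|\langle f_\omega\rangle|^2\le\langle f'_\omega\rangle$, where $f'$ is obtained by copying the face $\omega_i=0$ onto the face $\omega_i=1$.

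Start with $g$ at $\omega=0$ and $D$ elsewhere. The value is $\int g\,\mathcal D_{E,B}D=\int D\,\mathcal D_{E,B}D>0$. Copying in the directions of $E$ gives the second claim. Copying in all directions gives the first. ∎

## 3. A seminorm estimate for part of a product

In this section $(q_b)$ is a finite nonempty family of polynomials $\mathbb Z^L\to\mathbb Z^d$.

**Lemma 3.1.** There are $\kappa\ge1$, indices $b_1,\dots,b_\kappa$, and polynomials $r_\omega(n,h)$, for $\omega\in\{0,1\}^\kappa$ and $h\in(\mathbb Z^L)^\kappa$, such that $r_0=0$ and:

(i) If $h_i=0$ for all $i\ne j$, then $r_\omega(n,h)=q_{b_j}(n)-q_{b_j}(n+\omega_jh_j)$.

(ii) For every system, polynomial product $\Phi_n$ and functions $g_b$,
$$\mathbb E_n\int\Phi_n\prod_bT^{q_b(n)}g_b\ne0\quad\Longrightarrow\quad\mathbb E_{n,h}\int\prod_\omega\mathcal C^{|\omega|}T^{r_\omega(n,h)}\Phi_{n+\omega\cdot h}\ne0 .$$

*Proof.* Assume all functions bounded by $1$. Starting with the given mean $\Lambda_0$, we construct
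$$\Lambda_j=\mathbb E_{n,h_1,\dots,h_j}\int\prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}T^{r^j_\omega}\Phi_{n+\omega\cdot h}\prod_{u\in\mathcal Q_j}T^ug_u .$$
Here the $r^j_\omega$ and the members of the finite list $\mathcal Q_j$ are polynomials in $n,h_1,\dots,h_j$.

If $\mathcal Q_j$ is nonempty, choose $u^*\in\mathcal Q_j$ of least degree in $n$, and compose the integrand with $T^{-u^*}$. Use Cauchy–Schwarz to remove the factors $T^{u-u^*}g_u$ for which $u-u^*$ does not depend on $n$. To the product $\Theta_n$ of the remaining factors apply van der Corput's inequality
$$\|\mathbb E_n\Theta_n\|_2^2\le\mathbb E_{h_{j+1}}\mathbb E_n\int\Theta_n\overline{\Theta_{n+h_{j+1}}}.$$
We get $|\Lambda_j|^2\le\Lambda_{j+1}$. The new exponents are the $r^j_\omega-u^*$ and the surviving $u-u^*$, each evaluated at $n$ and at $n+h_{j+1}$.

The process stops. Indeed, let $w_k$ count the distinct top homogeneous parts in $n$ among members of $\mathcal Q_j$ of degree $k\ge1$. If $u^*$ has degree $k\ge1$, then $w_k$ decreases and $w_{k'}$ is unchanged for $k'>k$. If $u^*$ has degree $0$, the $w_k$ are unchanged and the next list has no member of degree $0$. So some $\mathcal Q_\kappa$ is empty, and (ii) holds with $r_\omega=r^\kappa_\omega-r^\kappa_0$.

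For (i), set $h_1=\dots=h_{j-1}=0$. By induction, all $r^{j-1}_\omega$ then equal one polynomial $\rho(n)$, and every member of $\mathcal Q_{j-1}$ has the form $\rho+q_b$. If the chosen member is $\rho+q_{b_j}$, then $r^j_\omega=-q_{b_j}(n+\omega_jh_j)$. Each later step with zero increment subtracts the same polynomial from all exponents. ∎

**Proposition 3.2.** Let $H$ be a saturated subgroup. There is a list $E(H)$ of saturated subgroups containing $H$, modulo each of which some $q_b$ is constant, with the following property. In every system, for every $H$-invariant $f$ and all $g_b$,
$$\mathbb E_n\int f\prod_bT^{q_b(n)}g_b\ne0\quad\Longrightarrow\quad\|f\|_{E(H)}>0. \tag{4}$$

*Proof.* Use downward induction on the rank of $H$. Say that a list *controls* if (4) holds for it. If some $q_b$ is constant modulo $H$, take $E(H)=(H)$. This covers $H=\mathbb Z^d$.

Otherwise apply Lemma 3.1 with $\Phi_n=f$. By (i), each $r_\omega$ with $\omega\ne0$ is nonconstant modulo $H$. Apply (R2) to the action of $\mathbb Z^d/H$ on $\mathcal I_H$. This gives a controlling list of saturated subgroups that strictly contain $H$. It remains to prove the following claim and apply it once to each entry of that list.

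*Claim: if $(E,G)$ controls and $G\supsetneq H$ is saturated, then $(E,E(G))$ controls.*

In the array space $Y$, consider the sequences $\Psi=(\prod_bT^{q_b(n)}g_b)_n$ for all choices of the $g_b$. Their span is an invariant algebra closed under conjugation. It is therefore dense in $L^p(\mathcal B)$ for $p<\infty$, where $\mathcal B$ is the invariant $\sigma$-algebra that they generate.

Let $f$ satisfy the hypothesis of (4), so that $\phi=\mathbb E(f|\mathcal B)\ne0$. Let $f'$ be the conditional expectation of $\phi$ on the $H$-invariant sets of $X$. Then $\int f'\bar f=\|\phi\|_2^2\ne0$, and so $\int f'\bar\phi=\|f'\|_2^2\ne0$. Thus $f'$ correlates with some $\Psi$. As $(E,G)$ controls, $\|f'\|_{E,G}>0$.

Lemma 2.1 gives $\|\phi\|_{E,G}>0$. A second application, with $g=f$ and $D=\phi$, gives
$$\mathbb E_{h\in E}\mathbb E_{v\in G}\int_YT^v\Delta_hf\cdot\overline{\Delta_h\phi}>0 .$$
By density and Hölder's inequality, we can replace the $2^{|E|}$ copies of $\phi$ or $\bar\phi$ by sequences $(\prod_bT^{q_b(n)}g_{b,\omega})_n$ and keep the expression nonzero. By Fubini,
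$$\mathbb E_n\int_{X^{[E]}}\mathbb E(f^{[E]}|\mathcal I_G)\prod_bT^{q_b(n)}\Big(\bigotimes_\omega g_{b,\omega}\Big)\ne0 .$$
The induction hypothesis for $G$ and Lemma 2.1 give $\|f^{[E]}\|_{E(G)}>0$. By (2), this proves the claim. ∎

**Corollary 3.3.** Let $L=1$, let $H$ be saturated, and let $\Phi_k=\prod_iT^{p_i(k)}f_i$ with every $f_i$ invariant under $H$. Suppose that
$$\mathbb E_k\int\Phi_k\prod_bT^{q_b(k)}g_b\ne0.$$
Then $\|\Phi_k\|_E>0$ for some $k\ge1$ and some list $E$ of saturated subgroups containing $H$, modulo each of which some $p_i-q_b$ is constant.

*Proof.* By Lemma 3.1 and Fubini, for some $k\ge1$,
$$\mathbb E_h\int\Phi_k\prod_{\omega\ne0}\prod_i\mathcal C^{|\omega|}T^{r_\omega(k,h)+p_i(k+\omega\cdot h)}f_i\ne0 .$$
Apply Proposition 3.2 in the variable $h$. Modulo each resulting group $G$, one of the displayed exponents is constant. Restrict that exponent to a variable $h_j$ with $\omega_j=1$. By Lemma 3.1(i), $(p_i-q_{b_j})(k+h_j)$ is constant modulo $G$. ∎

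## 4. Configurations

A *configuration of length* $\ell\ge0$ is a sequence
$$\Xi_m=\prod_{r=0}^sU^{q_r(m)}g_r\cdot\prod_{j=1}^\ell T_j^{p_j(m)}f_j$$
with the following properties:

* $U,T_1,\dots,T_\ell$ commute, and **every $f_j$ is $U$-invariant**;
* $s\ge0$ and the integer-valued polynomials $q_r$ are arbitrary;
* $p_j\in\mathcal P$, $p_j(0)=0$, and any two $p_j$ are equal or linearly independent.

It is *linear* if $p_j(m)=m$ and $q_r(m)=rm$.

Every sequence (1) is the integral of a configuration with $U=\mathrm{id}$. To see this, absorb constant terms into the functions, write proportional polynomials as integer multiples $c_jP$ of one $P\in\mathcal P$, and replace $T_j$ by $T_j^{c_j}$.

Writing $T^{\times t}$ for $t$ copies of $T$, define the lists
$$A_i=(T_iT_j^{-1})_{j\ne i,\ p_j=p_i},\qquad B_{i,t}=(A_i,T_i^{\times t}),\qquad E_{i,t}=(T_{i+1}^{\times t},\dots,T_\ell^{\times t}).$$

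**Lemma 4.1 (absorption).** Suppose $f_i=\mathcal D_{B_{i,t}}f$, where $f$ is $U$-invariant and $t\ge1$. Then there are an extension $(\tilde X,\tilde U,\tilde T_1,\dots,\tilde T_\ell)$ and a configuration $\tilde\Xi$ of length $\ell-1$ on it such that $\Xi_m=\mathbb E(\tilde\Xi_m|X)$ for all $m$.

Its factors outside the $\tilde U$-block are $\tilde T_j^{p_j(m)}(f_jv_j)$, $j\ne i$. Here $v_j$ is $\tilde T_i\tilde T_j^{-1}$-invariant, and $v_j=1$ if $p_j\ne p_i$. If $\Xi$ is linear, so is $\tilde\Xi$.

*Proof.* Let $J=\{j\ne i:p_j=p_i\}$ and $Z=X^{[B_{i,t}]}$. Index the coordinates of $Z$ by $\omega=(\xi,\eta)\in\{0,1\}^J\times\{0,1\}^t$. Define commuting measure preserving transformations of $Z$ as follows.

* For $j\in J$, $\tilde T_j$ acts as $T_j$ on coordinates with $\xi_j=0$, and as $T_i$ on the others.
* The remaining $\tilde T_j$, and $U$, act diagonally.
* $W$ acts on the coordinate $(\xi,\eta)$ as $T_i^{|\eta|}$.

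The coordinate $x_0$ is a factor map onto $X$, and $W$ fixes it. Write
$$\prod_{\omega\ne0}\mathcal C^{|\omega|}f(x_\omega)=\prod_{k=1}^tF_k\prod_{j\in J}v_j .$$
Here $F_k$ collects the factors with $|\eta|=k$. The function $v_j$ collects those with $\eta=0$ for which $j$ is the least index with $\xi_j=1$. These functions are $U$-invariant, and
$$WF_k=\tilde T_i^kF_k,\qquad Wv_j=v_j,\qquad\tilde T_iv_j=\tilde T_jv_j.$$
The conditional expectation of the whole product on $x_0$ is $f_i$. Hence
$$T_i^mf_i=\mathbb E\Big(\prod_k\tilde T_i^mF_k\prod_{j\in J}\tilde T_j^mv_j\,\Big|\,X\Big).$$

We now take a root of $W$; the exponents $t!/k$ below are as in [F15, Proposition 2.4]. Let $M=t!$ and $\tilde X=Z\times\{0,\dots,M-1\}$, with uniform measure on the second factor. Put $V(z,c)=(z,c+1)$ for $c<M-1$, and $V(z,M-1)=(Wz,0)$. Let $U$ and the $\tilde T_j$ act on $z$ alone, and set $\tilde U=UV$. Define
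$$w_0=M\,1_{\{c=0\}},\qquad w_{M/k}(z,c)=F_k(\tilde T_i^{\lfloor kc/M\rfloor}z)\quad(1\le k\le t),$$
and $w_r=1$ for the other $r\le M$.

Since $WF_k=\tilde T_i^kF_k$, we have $w_{M/k}(\tilde U^n(z,0))=F_k(\tilde T_i^{\lfloor kn/M\rfloor}z)$ for all $n$. Taking $n=mM/k$ gives
$$T_i^mf_i=\mathbb E\Big(\prod_{r=0}^M\tilde U^{rm}w_r\prod_{j\in J}\tilde T_j^mv_j\,\Big|\,X\Big).$$
Replace $m$ by $p_i(m)$ and multiply by the other factors of $\Xi_m$. The result is a configuration, because $\tilde U$ lifts $U$ and fixes every $f_jv_j$. In the linear case, merge $g_r$ with $w_r$. ∎

**Lemma 4.2.** We can write $f_\ell=f'+f''$, with both terms bounded and $U$-invariant, so that:

* $\|f''\|_{B_{\ell,t}}=0$ for all $t$;
* $f'$ lies in the $L^1$-closed span of the functions $\mathcal D_{B_{\ell,t}}f$, with $t\ge1$ and $f$ invariant under $U$.

*Proof.* Work on the factor $\mathcal I_U$. Let $f'$ be the conditional expectation of $f_\ell$ on the join of the increasing factors $\mathcal Z_{B_{\ell,t}}$. Use martingale convergence and the density of dual functions. ∎

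## 5. Polynomial subsequences

Let $\mathcal V$ be the space of sequences $\psi+e$, where $\psi$ is a nilsequence and $e$ is null along every $Q\in\mathcal P$. We have $\|\psi\|_\infty\le\|\psi+e\|_\infty$ whenever $e$ is null, because nilsequences are uniformly recurrent (see [Lei, Lemma 3.2]). Hence $\mathcal V$ is uniformly closed, and a null member of $\mathcal V$ is null along every $Q\in\mathcal P$.

**Proposition 5.1.** For every configuration, the sequence $b(m)=\int\Xi_m$ satisfies:

(I) If $\mathbb E_mb(m)\ne0$, then for every $j$ there is $t$ with $\|f_j\|_{B_{j,t}}>0$.

(II) $b\in\mathcal V$.

*Proof.* We induct on the length $\ell$. For $\ell=0$, (I) is empty and (II) is (R3). Let $\ell\ge1$. We prove the following statements, each for all configurations of length $\ell$:
$$(\mathrm S_i)\qquad \mathbb E_mb(m)\ne0\ \Longrightarrow\ \|f_i\|_{B_{i,t},E_{i,t}}>0\text{ for some }t.$$
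Statement $(\mathrm S_\ell)$ gives (I), by relabelling.

**Step 1: $(\mathrm S_1)$.** Put $P=p_1$, $J=\{j:p_j=P\}$ and $\phi_m=\prod_{j\in J}T_j^mf_j$. Let the basis $e_0,\dots,e_\ell$ of $\mathbb Z^{\ell+1}$ act as $U,T_1,\dots,T_\ell$.

Let $\mathcal G$ be the group of polynomials $\mathbb Z\to\mathbb Z^{\ell+1}$ of degree at most the largest degree in $\Xi$. It is free abelian of finite rank and acts on the array space $Y$. The polynomials with values in $\mathbb Ze_0$ form a saturated subgroup $H$, which fixes each $f_j$.

The maps $k\mapsto p_j(\cdot+k)e_j$ and $k\mapsto q_r(\cdot+k)e_0$ are polynomials $\mathbb Z\to\mathcal G$. So $k\mapsto(\Xi_{n+k})_n$ is a polynomial product on the $\mathcal G$-system $Y$. Its integral equals $\mathbb E_mb(m)\ne0$ for every $k$.

Apply Corollary 3.3 to the subproduct $\Phi_k=(\phi_{P(n+k)})_n$. We get $k$ and groups $G_1,\dots,G_\nu\le\mathcal G$ with $\|\Phi_k\|_{G_1,\dots,G_\nu}>0$. Repeating a group, we may assume $\nu\ge2$.

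Each of these groups $G$ contains $H$. It therefore contains $w(\cdot+k')-w(\cdot)$ for all $k'$, where
$$w=Pe_i\quad\text{or}\quad w=Pe_i-p_je_j,\qquad\text{for some }i\in J,\ j\notin J.$$
Since $w(0)=0$, the group $G(n)=\{v(n):v\in G\}$ contains all values of $w$. In the second case $P$ and $p_j$ are linearly independent. So in both cases $G(n)$ contains $ce_i$ for some integer $c\ge1$ independent of $n$.

Let $F$ be the list of the $\nu$ transformations $T_i$ so obtained, and put $\beta(m)=\|\phi_m\|_F^{2^\nu}$. By Fubini,
$$0<\|\Phi_k\|_{G_1,\dots,G_\nu}^{2^\nu}=\mathbb E_n\|\phi_{P(n+k)}\|_{G_1(n),\dots,G_\nu(n)}^{2^\nu}.$$
By monotonicity and (3), the term being averaged is at most a constant times $\beta(P(n+k))$. Thus $\beta$ is not null along $P$.

On the other hand,
$$\beta(m)=\int_{X^{[F]}}\prod_{j\in J}T_j^mf_j^{[F]}.$$
Composing with $T_1^{-m}$ shows that this is the integral of a configuration of length $|J|-1<\ell$. By (II), $\beta$ is not null, so $\mathbb E_m\beta(m)>0$.

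If $|J|\ge2$, then (R1) and (2) give $\|f_1\|_{F,A_1}>0$. If $|J|=1$, this is immediate. Monotonicity gives $(\mathrm S_1)$.

**Step 2: $(\mathrm S_i)$ implies $(\mathrm S_{i+1})$.** Let $\Gamma_n$ be $T_i^{-p_i(n)}$ applied to the product of all factors of $\Xi_n$ except the one containing $f_i$. Regard $\Gamma=(\Gamma_n)$ as a function on $Y$, now with the action of $\mathbb Z^{\ell+1}$. Let $D$ be its conditional expectation on the $U$-invariant sets of $X$.

Since $\int Df_i=\mathbb E_mb(m)\ne0$, we have $D\ne0$. Replacing $f_i$ by $\bar D$ gives a configuration with mean $\|D\|_2^2\ne0$. By $(\mathrm S_i)$, $\|D\|_{E,B}>0$, where $E=E_{i,t}$ and $B=B_{i,t}$ for some $t$. Lemma 2.1 gives
$$\mathbb E_{h\in E}\int_Y\Delta_h\Gamma\cdot\mathcal D_B(\Delta_hD)>0. \tag{5}$$
Expand the dual function and use Fubini to take the mean over $h$ first. Then (5) becomes
$$\mathbb E_m\int_{X^{[E]}}\prod_rU^{q_r(m)}g_r^{[E]}\cdot T_i^{p_i(m)}\mathcal D_B(D^{[E]})\cdot\prod_{j\ne i}T_j^{p_j(m)}f_j^{[E]}>0 .$$

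Apply Lemma 4.1 to this configuration, and then (I) for length $\ell-1$. For some $t'$, the function $f_{i+1}^{[E]}v_{i+1}$ has positive seminorm along the lift of $B_{i+1,t'}$, with the entry $T_{i+1}T_i^{-1}$ omitted if $p_{i+1}=p_i$.

If $p_{i+1}=p_i$, restore that entry by monotonicity and remove $v_{i+1}$ by (3). Otherwise $v_{i+1}=1$. In both cases $\|f_{i+1}^{[E]}\|_{B_{i+1,t'}}>0$. By (2) and monotonicity, $(\mathrm S_{i+1})$ holds with $t+t'$.

**Step 3: (II).** Write $f_\ell=f'+f''$ as in Lemma 4.2, and correspondingly $b=b'+b''$. Approximation of $f'$ in $L^1$ gives uniform approximation of $b'$. So $b'\in\mathcal V$, by Lemma 4.1 and induction.

Let $Q\in\mathcal P$. The sequence $|b''(Q(n))|^2$ is the integral of a configuration of length $\ell$ on $X\times X$. Its polynomials $p_j\circ Q-p_j(Q(0))$ are equal or independent exactly when the $p_j$ are. Its last function is a translate of $f''\otimes\overline{f''}$, whose $B_{\ell,t}$-seminorms all vanish by (3). By (I), $\mathbb E_n|b''(Q(n))|^2=0$. Thus $b''\in\mathcal V$. ∎

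## 6. Hardy subsequences

Fix an admissible $a$ and put $r_n=\lfloor a(n)\rfloor$. As in [F10], we use Taylor expansion. We do so along progressions whose step makes the leading coefficient constant.

**Lemma 6.1.** There are $K\ge1$, $\alpha\ne0$, a map $q:\mathbb N\to\mathbb N$, and real sequences $c_0,\dots,c_K$ with $c_K\equiv\alpha$, such that for each fixed $k\ge1$:

(i) $a(n+kq(n))=\sum_{i=0}^Kc_i(n)k^i+o(1)$ as $n\to\infty$;

(ii) $\frac1N\sum_{n\le N}\big(w(n+kq(n))-w(n)\big)\to0$, uniformly over sequences with $|w|\le1$.

*Proof.* We may assume that the Hardy field contains $\mathbb R(t)$. Choose $K\ge1$ with $a^{(K)}(t)\to0$. Then $t^K|a^{(K)}(t)|$ has a finite or infinite limit.

If the limit is finite, integration gives $a'=p'+O(1/t)$ for a real polynomial $p$. Thus $a=p+O(\log t)$, and $p$ is nonconstant by admissibility. Since $a(n+k)=a(n)-p(n)+p(n+k)+o(1)$, we take $q=1$ and replace $K$ by $\deg p$.

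If the limit is infinite, then $\rho(t)=|a^{(K)}(t)|^{-1/K}$ tends to infinity and is $o(t)$. The function $ta^{(K+1)}/a^{(K)}$ has a limit, which is finite because $t^{-K}\le|a^{(K)}|\le1$ eventually. Hence $a^{(K)}(t')/a^{(K)}(t)\to1$ when $t\to\infty$ and $t'/t\to1$.

Starting from a large $N_0$, put
$$N_{i+1}=N_i+\big\lceil\sqrt{N_i\rho(N_i)}\,\big\rceil,\qquad q(n)=\lceil\rho(N_i)\rceil\quad(N_i\le n<N_{i+1}).$$
Taylor's formula with Lagrange remainder gives (i), with $\alpha=\pm1/K!$. On the $i$th block $q$ is constant and $o(N_{i+1}-N_i)$, and the block has length $o(N_i)$. This gives (ii). ∎

**Proposition 6.2.** For every linear configuration, $\frac1N\sum_{n\le N}\Xi_{r_n}\to\mathbb E_m\Xi_m$ in $L^2$.

*Proof.* We induct on $\ell$. The case $\ell=0$ is (R4). Let $\ell\ge1$ and assume all functions bounded by $1$. Since $T_jU^{-r}$ acts as $T_j$ on $U$-invariant functions, (R1) gives
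$$\|\mathbb E_m\Xi_m\|_2\le\|f_j\|_{B_{j,s+1}}. \tag{6}$$
For all linear configurations of length $\ell$ we prove
$$(\mathrm S'_i)\qquad\limsup_N\Big\|\frac1N\sum_{n\le N}\Xi_{r_n}\Big\|_2>0\ \Longrightarrow\ \|f_i\|_{B_{i,t},E_{i,t}}>0\text{ for some }t.$$
Under this hypothesis, let $\zeta_N$ be the conjugate of the $N$th average. Choose $\mathcal U$ so that
$$\lim_{N\to\mathcal U}\frac1N\sum_{n\le N}\int\zeta_N\,\Xi_{r_n}>0. \tag{7}$$

**Step 1: $(\mathrm S'_1)$.** Write $\Xi_m=\prod_{j=1}^MT_j^mf_j$, where the pairs $(T_j,f_j)$ with $j>\ell$ are the pairs $(U^r,g_r)$. On $\hat X=X\times[0,1)^M$, let $S_j^\tau$ send $x$ to $T_j^{\lfloor\theta_j+\tau\rfloor}x$ and $\theta_j$ to $\{\theta_j+\tau\}$. These suspension flows commute, preserve measure and are strongly continuous.

Let $\chi=\delta^{-M}1_{[0,\delta)^M}(\theta)$. If $\{a(n)\}<1-\delta$, then
$$\int_{\hat X}\zeta_N\,\chi\prod_{j\le M}S_j^{a(n)}f_j=\int_X\zeta_N\,\Xi_{r_n}.$$
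Both sides are always bounded by $1$, and $a(n)$ is equidistributed modulo $1$ by [Bo]. So for small $\delta$, the limit in (7) stays nonzero when the left side is substituted.

Let $\hat Y$ be the array space over $\hat X$. Let $\mathbb Z^{M(K+1)}$ act on it, with the basis vector $e_{j,i}$ acting as $(S_j^{c_i(n)})_n$. Put $\pi_j(k)=\sum_{i=0}^Kk^ie_{j,i}$. By Lemma 6.1(i) and strong continuity,
$$T^{\pi_j(k)}f_j=\big(S_j^{a(n+kq(n))}f_j\big)_n\quad\text{in }L^2(\hat Y).$$
By Lemma 6.1(ii), with $\zeta=(\zeta_N)$, the integral $\int_{\hat Y}\zeta\chi\prod_{j\le M}T^{\pi_j(k)}f_j$ is the same nonzero number for all $k\ge1$.

The group $H=\langle e_{j,i}:j>\ell\rangle$ fixes $f_1,\dots,f_\ell$. Apply Corollary 3.3 to $\Phi_k=\prod_{j\le\ell}T^{\pi_j(k)}f_j$. The polynomials of all other factors take values in $H$. So each resulting group contains all $\pi_j(k')-\pi_j(0)$ for some $j\le\ell$. Being saturated, it contains $e_{j,K}$, which acts as $S_j^\alpha$.

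Using Lemma 6.1(ii) again to remove the shift $kq(n)$, we get
$$\|\Phi\|_{S_{j_1}^\alpha,\dots,S_{j_\nu}^\alpha}>0,\qquad\text{where }\Phi=\Big(\prod_{j\le\ell}S_j^{a(n)}f_j\Big)_n,$$
for some $\nu\ge2$ and $j_1,\dots,j_\nu\le\ell$.

We can replace each $S_j^\alpha$ here by $S_j^1$, one at a time. Indeed, let $F'$ list the other entries, and put
$$\gamma(\tau)=\|\Phi\cdot S_j^\tau\bar\Phi\|_{F'}^{2^{\nu-1}}=\mathbb E_{h\in F'}\int\Delta_h\Phi\cdot S_j^\tau\overline{\Delta_h\Phi}.$$
This function is nonnegative, uniformly continuous and positive definite. So $\gamma(\tau)=\int e^{2\pi i\tau x}d\sigma(x)$ for a positive measure $\sigma$. Since $\mathbb E_k\gamma(\alpha k)>0$, nonnegativity and uniform continuity show that the mean of $\gamma$ over $\mathbb R$ is positive. That mean is $\sigma(\{0\})$. Hence $\mathbb E_k\gamma(k)=\sigma(\mathbb Z)>0$, as required.

As $S_j^1=T_j\times\mathrm{id}$, for $F=(T_{j_1},\dots,T_{j_\nu})$ we obtain
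$$\mathbb E_{h\in F}\lim_{N\to\mathcal U}\frac1N\sum_{n\le N}\int_{\hat X}\prod_{j\le\ell}S_j^{a(n)}\Delta_hf_j>0. \tag{8}$$
The integral is a convex combination of the numbers $\beta_{h,\epsilon}(r_n)$, $\epsilon\in\{0,1\}^\ell$, where
$$\beta_{h,\epsilon}(m)=\int_X\prod_{j\le\ell}T_j^{m+\epsilon_j}\Delta_hf_j.$$
Composing with $T_1^{-m}$ shows that $|\beta_{h,\epsilon}|^2$ is the integral of a linear configuration of length $\ell-1$ on $X\times X$. By induction, (R1) and (3),
$$\lim_N\frac1N\sum_{n\le N}|\beta_{h,\epsilon}(r_n)|^2=\mathbb E_m|\beta_{h,\epsilon}(m)|^2\le\|\Delta_hf_1\|_{A_1,T_1}^2 .$$
For $\ell=1$ the inequality is immediate. Now (8) and (2) give $\|f_1\|_{F,A_1,T_1}>0$, which proves $(\mathrm S'_1)$.

**Step 2: $(\mathrm S'_i)$ implies $(\mathrm S'_{i+1})$.** On the array space over $X$, put
$$\Gamma_{N,n}=T_i^{-r_n}\Big(\zeta_N\prod_{j\le M,\ j\ne i}T_j^{r_n}f_j\Big).$$
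Let $D$ be its conditional expectation on the $U$-invariant sets of $X$. By (7), $D\ne0$. With $\bar D$ in place of $f_i$, and the same $\zeta_N$, the limit in (7) is $\|D\|_2^2>0$. So $(\mathrm S'_i)$ applies to that configuration. Lemma 2.1 then gives (5), with $E=E_{i,t}$ and $B=B_{i,t}$ for some $t$.

Let $\Xi^h$ be the configuration with functions $\Delta_hg_r$ and $\Delta_hf_j$, except that its $i$th function is $\mathcal D_B(\Delta_hD)$. Then (5) reads
$$\mathbb E_{h\in E}\lim_{N\to\mathcal U}\int\Delta_h\zeta_N\cdot\frac1N\sum_{n\le N}\Xi^h_{r_n}>0 .$$
By Lemma 4.1 and induction, the inner average converges in $L^2$ to $\mathbb E_m\Xi^h_m$. By (6), this limit has norm at most $\|\Delta_hf_{i+1}\|_{B_{i+1,s+1}}$. Hence $\|f_{i+1}\|_{E,B_{i+1,s+1}}>0$ by (2), which proves $(\mathrm S'_{i+1})$.

**Step 3.** Write $f_\ell=f'+f''$ as in Lemma 4.2. For $f''$ both limits are zero, by $(\mathrm S'_\ell)$ and (6). For a dual function $\mathcal D_{B_{\ell,t}}f$ with $f$ invariant under $U$, the proposition holds by Lemma 4.1 and induction. By approximation it holds for $f'$ with convergence in $L^1$. The averages are uniformly bounded, so they also converge in $L^2$. ∎

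## 7. Proofs of the main results

**Proof of Theorem B.** The case $r_n=\lfloor a(n)\rfloor$ is Proposition 6.2 with $U=\mathrm{id}$.

For primes we use [KT, Theorem 1.2]. It says that if the averages along $\lfloor(Wn+r)^c\rfloor$ converge in $L^2$ to one function for all $W,r\in\mathbb N$, then the averages along $\lfloor\wp_n^c\rfloor$ converge to that function. The hypothesis holds because $(Wt+r)^c$ is admissible. ∎

**Proof of Theorem A.** Proposition 5.1(II) gives $C=\psi+e$, with $e$ null along every $Q\in\mathcal P$. By [F15, Proposition 2.4], every nilsequence is a uniform limit of linear correlations. The sequences (1), over all systems and all $\ell$, form an algebra closed under conjugation, as one sees from products and disjoint unions of systems. So do the linear ones. Hence $|e|^2$ is a uniform limit of sequences (1), which can be taken linear if $C$ is linear.

If $C$ is linear, Theorem B shows that the mean of $|e|^2$ along each of its sequences $r_n$ equals the mean along $n$, which is zero. This proves (b), except for $\wp_n^c$ with integer $c$, which is part of (a).

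It remains to treat $Q(\wp_n)$. Let $u(n)=|e(Q(n))|^2$, let $\Lambda'(n)$ be $\log n$ on primes and $0$ elsewhere, and let $W$ be the product of the primes below $w$. By [FHK, Proposition 3.6],
$$\lim_{w\to\infty}\limsup_{N\to\infty}\max_{r\le W,\ (r,W)=1}\Big|\frac1N\sum_{n\le N}\Big(\frac{\varphi(W)}W\Lambda'(Wn+r)-1\Big)v(Wn+r)\Big|=0$$
whenever $v(n)$ is the integral of a polynomial product. By the prime number theorem in progressions, this passes to uniform limits, so it holds for $v=u$.

Since $u$ is null, it is null along every progression $Wn+r$. Averaging over $r$ and letting $w\to\infty$ gives $\frac1N\sum_{n\le N}\Lambda'(n)u(n)\to0$. By the prime number theorem, $e$ is null along $Q(\wp_n)$. ∎

**Proof of Corollary C.** Let $C(m)=\mu(A\cap\bigcap_jT_j^{-m}A)$. The uniform form of the Furstenberg–Katznelson theorem [BHMP] gives $\delta>0$ such that $\mathbb E_nC(Wn)\ge\delta$ for all $W\in\mathbb N$. With Theorem B, this settles the first case.

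For $r_n=Q(n)$ we may assume $Q\in\mathcal P$, by inverting the $T_j$ if necessary. Take $\psi$ from Theorem A and a basic nilsequence $F(g^mx)$ within $\delta/4$ of it. Choose $W$ such that the closure $Z$ of $\{g^{Wm}x\}$ is connected, and choose $z$ with $W\mid Q(z)$.

An ergodic translation of a connected nilmanifold has equidistributed orbits along every nonconstant integer polynomial [F08]. Thus $g^{Wn}x$ and $g^{Q(Wn+z)}x$ are both equidistributed in $Z$. Since $C-\psi$ is null along $Wn$ and along $Q(Wn+z)$, we get $\mathbb E_nC(Q(Wn+z))\ge\delta/2$. Therefore $\mathbb E_nC(Q(n))\ge\delta/(2W)$. ∎
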